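\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathcal I}
\newcommand{\Y}{\mathcal Y}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\h}{\mathfrak h}
\newcommand{\e}{\mathbf e}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\cum}{cum}
\DeclareMathOperator{\bias}{bias}

\begin{document}

\title{Poisson spacings for finite Bernoulli convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

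\begin{abstract}
We show that for Lebesgue almost every $\lambda\in(1/2,1)$ the $2^n$ sums
$\sum_{j<n}a_j\lambda^j$ with $a_j\in\{0,1\}$, rescaled by the distribution
function of the Bernoulli convolution, converge locally in distribution to the
Poisson process. In particular all their spacing distributions are Poissonian,
as conjectured by Benjamini and Solomyak. The proof rests on energy estimates at
the scale of the mean spacing, for sums in which a few digits may equal $2$. As
applications we find the limiting covering multiplicities of balls centred at
these sums, and obtain the large intersection property of associated limsup sets.
\end{abstract}

\maketitle

\section{Introduction}

The spacing statistics of finite Bernoulli convolutions were first studied by
Benjamini and Solomyak \cite{BS}. Given $\lambda\in(1/2,1)$ and a word
$a\in\{0,1\}^n$, put
\[a(\lambda)=\sum_{j=0}^{n-1}a_j\lambda^j.\]
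As $n\to\infty$, these $2^n$ points equidistribute with respect to the Bernoulli
convolution $\nu_\lambda$, whose support is $\Sigma_\lambda=[0,1/(1-\lambda)]$.
Let $F_\lambda$ be the distribution function of $\nu_\lambda$, and let
$\xi_1\le\dots\le\xi_{2^n}$ be the numbers $F_\lambda(a(\lambda))$ in increasing
order. Conjecture 1 of \cite{BS} asserts that for almost every $\lambda$ they
follow the Poisson model, in which the spacings $2^n(\xi_{i+k}-\xi_i)$ have the
limiting density $t^{k-1}e^{-t}/(k-1)!$ for each $k\ge1$. Some parameters must be
excluded. If $1/\lambda$ is a Pisot number then most spacings vanish, and if it
is a Garsia number then the points $a(\lambda)$ are $c2^{-n}$-separated.

Much is known about the limit measure. In 1995, Solomyak \cite{So} proved that
$\nu_\lambda$ has a density $f_\lambda\in L^2$ for almost every $\lambda$; see
\cite{PS,Ho,Sh} for later developments. Less is known at the scale $2^{-n}$,
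which is exponentially finer than the scale $\lambda^n$ of the $n$th generation.
Benjamini and Solomyak \cite{BS} bounded the average over $\lambda$ of the pair
correlation function from below. They also bounded it from above on compact
subintervals of the transversality interval $(1/2,0.668)$. In 2018, Baker
\cite{Ba} showed that for any sequence $\omega_n\to\infty$ and almost every
$\lambda$ in that interval, almost every point of $\Sigma_\lambda$ is within
$\omega_n2^{-n}$ of some $a(\lambda)$ for infinitely many $n$. Poisson statistics
are known when the powers $\lambda^j$ are replaced by $n$ independent random
weights \cite{BCMN}, and for typical dilates of lacunary sequences \cite{RZ}. To
our knowledge, the spacing distribution in the present problem has not been
determined on any set of parameters of positive measure.

Our estimates resemble the energy method for limsup sets. That method goes back to Persson
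and Reeve \cite{PR} and Persson \cite{Pe}, and was carried to metric spaces by Hu,
Li and Yang \cite{HLY}. In \cite{HLY} a measure is placed on the $n$th generation
of a limsup set. Its energy is split into a diagonal and an off-diagonal part, and
the latter is compared with the energy of the ambient measure. A bound for this
one quadratic quantity forces the generation to be well spread. We estimate
energies at the scale $2^{-n}$, and we do so for a larger family of sums, in
which a few digits equal $2$. It turns out that quadratic information on the
larger family determines the whole local law of the original one.

\begin{dfn}
The local process at $x\in\R$ is
\[\eta_{n,x}=\sum_{a\in\{0,1\}^n}\delta_{2^n(a(\lambda)-x)}.\]
For $t\ge0$, we denote by $\Pi_t$ the Poisson process on $\R$ of constant
intensity $t$. Locally finite counting measures carry the vague topology.
\end{dfn}

\begin{thm}\label{main}
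For almost every $\lambda\in(1/2,1)$ the following holds. If $a_*$ is uniformly
distributed in $\{0,1\}^n$, then
\[\sum_{a\ne a_*}\delta_{2^n(F_\lambda(a(\lambda))-F_\lambda(a_*(\lambda)))}\]
converges in distribution to $\Pi_1$ as $n\to\infty$.
\end{thm}

\begin{cor}\label{gaps}
For almost every $\lambda\in(1/2,1)$, all $k\ge1$ and all $t_1,\dots,t_k\ge0$,
\[\lim_{n\to\infty}2^{-n}\#\{i\le 2^n-k\colon 2^n(\xi_{i+j}-\xi_{i+j-1})>t_j
\text{ for }1\le j\le k\}=e^{-t_1-\dots-t_k}.\]
In particular, the spacings $2^n(\xi_{i+k}-\xi_i)$ have the conjectured limiting
distribution for every $k$.
\end{cor}

Theorem \ref{main} will be deduced from a statement about the points before
rescaling.

\begin{thm}\label{local}
For almost every $\lambda\in(1/2,1)$ the following holds. Let $x$ be uniformly
distributed in a bounded open interval containing $\Sigma_\lambda$. Then
$(x,\eta_{n,x})$ converges in distribution to a pair $(x,\eta)$ such that,
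conditionally on $x$, the process $\eta$ has the law of $\Pi_{f_\lambda(x)}$.
Moreover, for each $R>0$ the variables $\eta_{n,x}([-R,R])$ are uniformly
integrable.
\end{thm}

\begin{rem}
The parameter is fixed in these results, and the limits are taken along all $n$.
The convergence is in distribution. We do not claim convergence of unbounded
statistics such as correlation sums.
\end{rem}

Two further ingredients are needed besides the energy estimates. The first
replaces transversality: for typical $\lambda$, few polynomials with small integer
coefficients come close to having a double zero at $\lambda$. This is related to
restricted projection theorems such as \cite{GGW}. We derive it from an inequality
of Regev and Stephens-Davidowitz \cite{RS}, by an integration by parts in the
spirit of compensated compactness \cite{Ta}. The second is an averaging argument.
As $\lambda$ varies, the points $a(\lambda)$ trace nearly straight lines, and we
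average along these. That idea is familiar from Davidson's problem on stationary
line processes, where Kallenberg's lattice example \cite{Ka} shows that it cannot
suffice alone. The digit $2$ is what excludes such behaviour here.

Section 2 collects notation and auxiliary facts. Section 3 contains the proofs of
the results above. In Section 4 we apply them to covering multiplicities and to
limsup sets.

\section{Preliminaries}

We fix an interval $\I=[\lambda_-,\lambda_+]$ with
$1/2<\lambda_-<0.54<\lambda_+<1$. Throughout, $n$ is large, $N=2^n$ and
$\e(t)=e^{2\pi it}$. We write $|E|$ for the Lebesgue measure of a subset of $\R$
or $\R^2$. Constants $C$, and those implied by $\ll$ and $O(\cdot)$, may depend on
$\I$ and on parameters that have been fixed, but never on $n$.

\subsection{Polynomials with bounded coefficients}
We identify $y\in\Z^n$ with the polynomial $y(\lambda)=\sum_{j<n}y_j\lambda^j$,
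and a prime always denotes a derivative. The Euclidean norm of $y$ is $|y|_2$, and
$\|y\|$ is the number of its nonzero entries.

\begin{lem}\label{compact}
For every $M\ge1$ there are $K$ and $C$ such that each polynomial $g$ with integer
coefficients of modulus at most $M$ and with $g(0)\ne0$ satisfies
\[\max_{0\le i<K}|g^{(i)}(\lambda)|\ge C^{-1}\quad(\lambda\in\I),\qquad
|\{\lambda\in\I\colon|g(\lambda)|\le t\}|\le Ct^{1/K}\quad(t>0).\]
\end{lem}

\begin{proof}
If the first claim failed, a coefficientwise limit would give a nonzero analytic
function on the unit disc vanishing to infinite order at a point of $\I$. For the
second, split $\I$ into $O(1)$ intervals on each of which one derivative of order
less than $K$ has modulus at least $1/(2C)$. Then apply the usual sublevel set
estimate.
\end{proof}

\begin{dfn}
Let $\Y_n$ be the set of $y\in\{0,\pm1,\pm2\}^n$ such that the set
$\{j\colon|y_j|=2\}$ has at most $n/\log n$ elements and lies in one residue class
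modulo $10$.
\end{dfn}

\begin{lem}\label{trans}
Let $y\in\Y_n\setminus\{0\}$, and write $y(\lambda)=\lambda^jg(\lambda)$ with
$g(0)\neq0$. Then $|\lambda g'(\lambda)-2g(\lambda)|\ge0.1$ for
$0\le\lambda\le0.54$.
\end{lem}

\begin{proof}
We have $\lambda g'-2g=\sum_i(i-2)g_i\lambda^i$, and the term $i=0$ has modulus at
least $2$. Also
$\sum_{i\ge1}|i-2|\lambda^i=\lambda+\lambda^3/(1-\lambda)^2<1.29$. The
coefficients $\pm2$ add at most
$\max_{1\le i\le10}|i-2|\lambda^i+\sum_{i\ge11}(i-2)\lambda^i<0.57$.
\end{proof}

\subsection{Discrete Gaussian measures}
Let $Q$ be a positive definite quadratic form on $\R^n$, and give $\Z^n$ the
probability measure proportional to $e^{-Q}$. Linear forms then have mean zero,
and their fourth cumulant is
\[\cum(u,v,w,z)=\E(uvwz)-\E(uv)\E(wz)-\E(uw)\E(vz)-\E(uz)\E(vw).\]
Part (1) below is classical, and part (2) is due to Regev and Stephens-Davidowitz
\cite{RS}. We include the short proofs.

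\begin{lem}\label{gauss}
Let $u,v,u_1,u_2,v_1,v_2$ be linear forms.
\begin{enumerate}
\item If $u^2\le Q$, then $\E u^2\le1/2$, and $\E u^4$ is bounded by an absolute
constant.
\item $\Cov(u^2,v^2)\ge2(\E uv)^2$.
\item $4|\cum(u_1,u_2,v_1,v_2)|\le\sum_{i,j=1}^2\Cov(u_i^2,v_j^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $u=Q(\cdot,x)$, so that $Q(x)\le1$. By Poisson summation,
$\sum_ye^{-Q(y-z)}$ is largest at $z=0$. Taking $z=tx/2$ gives
$\E e^{tu}\le e^{t^2/4}$ for all real $t$, which implies both bounds.

(2) Let $y,\tilde y$ be independent samples, and put $z_\pm=y\pm\tilde y$. The
pair $(z_+,z_-)$ ranges over all pairs congruent modulo $2$, and
$Q(y)+Q(\tilde y)=(Q(z_+)+Q(z_-))/2$. Hence $z_+$ and $z_-$ are independent and
identically distributed given their common class. By Jensen's inequality,
\[2\Cov(u^2,v^2)=\E[(uv)(z_+)\,(uv)(z_-)]\ge(\E[(uv)(z_+)])^2=4(\E uv)^2.\]

(3) By (2), the four numbers
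$\cum(u_1+\sigma u_2,u_1+\sigma u_2,v_1+\tau v_2,v_1+\tau v_2)$, where
$\sigma,\tau=\pm1$, are nonnegative. Their sum is
$4\sum_{i,j}\cum(u_i,u_i,v_j,v_j)\le4\sum_{i,j}\Cov(u_i^2,v_j^2)$. Their sum with
the signs $\sigma\tau$ is $16\cum(u_1,u_2,v_1,v_2)$.
\end{proof}

\subsection{Poisson processes and large intersections}
Sums and products over the points of a counting measure are taken with
multiplicity. A point process $\eta$ has the law of $\Pi_t$ if and only if
$\E\prod_{u\in\eta}(1-h(u))=\exp(-t\int h)$ for all $h\in C_c(\R)$ with
$0\le h\le1$. The Mecke formula states that
\begin{equation}\label{mecke}
\E\sum_{u\in\Pi_t}\Phi(u,\Pi_t-\delta_u)=t\int\E\Phi(u,\Pi_t)\,du
\end{equation}
for measurable $\Phi\ge0$. See \cite{LP} for both facts.

For a compact interval $\Sigma$ and $0<t<1$, let $\mathcal G^t(\Sigma)$ be
Falconer's class of sets with large intersections \cite{Fa,HLY}. It is closed
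under countable intersections, and its members have Hausdorff dimension at least
$t$. Put $I_t(E)=\int_E\int_E|x-y|^{-t}\,dx\,dy$. In Section 4 we use the
following case of \cite[Theorem 1.1]{HLY}.

\begin{thm}[\cite{HLY}]\label{hly}
Let $B_i$ be balls in $\Sigma$ with diameters decreasing to $0$, such that
$\limsup B_i$ has full measure in $\Sigma$. Let $E_i\subset B_i$ be nonempty open
sets with $\sup_iI_t(E_i)|B_i|/|E_i|^2<\infty$. Then
$\limsup E_i\in\mathcal G^t(\Sigma)$.
\end{thm}

\section{Proofs of Theorems \ref{main} and \ref{local}}

Subsections 3.1 and 3.2 control approximate double zeros, and Subsection 3.3 turns
this into energy estimates. In Subsection 3.4 we deduce that the digits of nearby
points are jointly almost independent. Subsection 3.5 shows that words containing
a few digits $2$ have the expected intensity, even given the nearby words and some
of their digits. A translation then yields a form of the Mecke formula.

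\subsection{A theta function}
The notation introduced here is used only in this subsection and the next. Put
$\I_0=[0.54,\lambda_+]$ and
\[\h=\log\sum_{j\in\Z}e^{-2j^2/3}=0.7750\ldots.\]
Note that $\frac54\log(1/\lambda)<\h$ on $\I_0$. For $r,d\ge0$, $\lambda\in\I_0$
and an integer $k$, consider the linear forms $Y_i=e^{r-id}y^{(i)}(\lambda)$ of
$y$, and define
\[Q=\frac23|y|_2^2+\sum_{0\le i<k}Y_i^2,\qquad
\Theta(r,d,\lambda)=\sum_{y\in\Z^n}e^{-Q(y)},\qquad G=\h n-\log\Theta.\]
Clearly $G\ge0$.

\begin{lem}\label{base}
For every $\epsilon>0$ there is $K$ such that, for large $n$, all $k\ge K$ and all
$r,d,\lambda$ as above,
\[G\ge\min\{\tfrac54(r-Kd),\h n\}-\epsilon n.\]
\end{lem}

\begin{proof}
Choose $M$ with $1+\sum_{|j|>M}e^{-2j^2/3}\le e^{\epsilon/2}$. Take $K$ from Lemma
\ref{compact} for the bound $2M$, and put $\varrho=r-Kd$. The vectors with
$\max_{i<K}|Y_i|>n$ contribute at most $e^{\h n-n^2}\le1$ to $\Theta$. The others
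satisfy $|y^{(i)}(\lambda)|\le ne^{-\varrho}$ for $i<K$. Group them according to
the vector $\hat y=(y_j1_{|y_j|>M})_j$.

Suppose that two members of a group first differ at position $j$. Lemma
\ref{compact}, applied to their difference divided by $\lambda^j$, gives
$1\ll n^K\lambda^{-j}e^{-\varrho}$. Hence $j\h\ge\frac54\varrho-C\log n$. So all
members of a group share their first $j_0$ entries, for some $0\le j_0\le n$ with
$j_0\h\ge\min\{\frac54\varrho,\h n\}-C\log n$. The group contributes at most
$e^{-2|\hat y|_2^2/3}e^{\h(n-j_0)}$. Summing over $\hat y$ gives
$\Theta\le1+e^{\epsilon n/2+\h(n-j_0)}$.
\end{proof}

\begin{pro}\label{theta}
For every $\epsilon\in(0,1/4)$ there are $k$ and $\beta>0$ such that
\[\Theta(0.692n,0.347n,\lambda)\le e^{6\epsilon n}\]
for all $\lambda\in\I_0$ outside a set of measure $O(ne^{-\beta\epsilon n})$.
\end{pro}

\begin{proof}
Take $K$ from Lemma \ref{base}, and fix an integer $k\ge K(K+2)/\epsilon$. We work
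on the box
\[\mathcal D=\{0\le r\le(K+1)n,\quad\epsilon n/K\le d\le n,\quad\lambda\in\I_0\},\]
where $r-kd\le-n$. Expectations refer to the measure proportional to $e^{-Q}$. Put
\[p_i=2\E Y_i^2\quad(i<k),\qquad
\Gamma=4\sum_{i<j<k}(j-i)^2\Cov(Y_i^2,Y_j^2),\qquad
\Delta=\sum_{i<k-1}(1-p_i)p_{i+1}.\]
By Lemma \ref{gauss} we have $0\le p_i\le1$, every term of $\Gamma$ is
nonnegative, and $\Gamma\ll1$.

\smallskip
\noindent(i) \emph{Derivatives in $r$ and $d$.}
Differentiation gives $G_r=\sum p_i$, $G_d=-\sum ip_i$ and
\[\partial_rp_i=2p_i-4\sum_j\Cov(Y_i^2,Y_j^2),\qquad
\partial_dp_i=-2ip_i+4\sum_jj\Cov(Y_i^2,Y_j^2).\]
Therefore
\begin{equation}\label{div}
-\partial_r\sum_ii^2p_i-\partial_d\sum_iip_i=\Gamma.
\end{equation}

\noindent(ii) \emph{Derivatives in $\lambda$.}
Let $D=e^{-d}\partial_\lambda$, so that $DY_i=Y_{i+1}$. Then $DG=\E DQ=O(1)$ and
\[D^2G=\E D^2Q-\Var(DQ)\ge2\sum_{i<k}\E(Y_{i+1}^2+Y_iY_{i+2})
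-4\E\Big(\sum_{i<k}Y_iY_{i+1}\Big)^2.\]
Since $Y_k^2+Y_{k+1}^2\ll e^{-2n}Q$, the terms containing $Y_k$ or $Y_{k+1}$ are
$O(1/n)$. For distinct $i,j<k$, Lemma \ref{gauss}(2) gives
$|\E Y_iY_j|\le\sqrt\Gamma$. Two of the indices $i,i+1,j,j+1$ are even and two are
odd, so Lemma \ref{gauss}(3) gives $|\cum(Y_i,Y_{i+1},Y_j,Y_{j+1})|\le\Gamma$ for
$i,j<k-1$. Hence
\[4\E(Y_iY_{i+1}Y_jY_{j+1})=1_{i=j}\,p_ip_{i+1}+O(\sqrt\Gamma),\]
and we obtain
\begin{equation}\label{second}
\Delta\le D^2G+C\sqrt\Gamma+C/n.
\end{equation}

\noindent(iii) \emph{A comparison function.}
Choose a smooth function $\psi_1$ with $0\le\psi_1'\le1$, with $\psi_1''$ bounded,
and with $\min\{t,\h\}-\epsilon\le\psi_1(t)\le\min\{t,\h\}$. Choose a smooth
function $\psi_2$ on $[0,1]$ with $\psi_2'\ge\epsilon$, with
$\psi_2(t)=\epsilon t$ for $t\le1/2$, and with $\psi_2(1)\ge1$. Set
\[\Psi(r,d)=n\psi_1\Big(\frac{5r-d}{4n}\Big)-n\psi_2\Big(\frac dn\Big)-3\epsilon n.\]
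On the faces $r=0$ and $d=n$ of $\mathcal D$ we have $\Psi\le0\le G$. On the faces
$r=(K+1)n$ and $d=\epsilon n/K$ we have $\Psi\le G$ by Lemma \ref{base}.

Let $\theta=\Psi_r\in[0,5/4]$. Put $q_0=\min\{\theta,1\}$,
$q_1=\max\{\theta-1,0\}$ and $q_i=0$ for $i\ge2$. Since $q_1\le\psi_1'/4$, the
function $\sigma=-\Psi_d-q_1$ satisfies $\sigma\ge\epsilon$. The functions $q_i$
and $\sigma$ are bounded and Lipschitz with constant $O(1/n)$. Define
\[S_0=\sum_i(p_i-q_i),\qquad S_1=\sum_ii(p_i-q_i),\qquad S_2=\sum_ii^2(p_i-q_i).\]
Then
\[S_0S_2-S_1^2=\sum_{i<j}(j-i)^2(p_i-q_i)(p_j-q_j).\]
If $\Delta=0$, then both $p$ and $q$ have the form $(1,\dots,1,t,0,\dots,0)$ with
$0\le t\le1$. Two such vectors are comparable coordinatewise, so the last sum is
nonnegative. By compactness of the range $[0,1]^k\times[0,5/4]$ of $(p,\theta)$,
there is $C_0=C_0(\epsilon,k)>0$ such that in all cases
\begin{equation}\label{alg}
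S_0S_2-S_1^2\ge-\epsilon^2/2-C_0\Delta.
\end{equation}

\noindent(iv) \emph{Integration by parts.}
Let $V=e^{\beta(\Psi-G)}$ with $0<\beta<1$. Then $V_r=-\beta S_0V$ and
$V_d=\beta(S_1-\sigma)V$. Consider the divergence
\[\mathcal X=-\partial_r(S_2V)-\partial_d((S_1+\sigma)V)+\beta C_0D(V\,DG).\]
By \eqref{div}, \eqref{second} and \eqref{alg}, almost everywhere on $\mathcal D$,
\begin{align*}
\mathcal X/V&=\Gamma+O(1/n)+\beta(S_0S_2-S_1^2+\sigma^2)
+\beta C_0D^2G-\beta^2C_0(DG)^2\\
&\ge\Gamma-C\beta\sqrt\Gamma+\beta\epsilon^2/2-C\beta^2-C/n,
\end{align*}
where $C$ does not depend on $\beta$. As
$\Gamma-C\beta\sqrt\Gamma\ge-C^2\beta^2$, we can fix $\beta\le\epsilon/(2K)$ so
small that $\mathcal X\ge\beta\epsilon^2V/4$ for large $n$.

Now integrate over $\mathcal D$. On the four faces considered in (iii) we have
$V\le1$, so they contribute $O(n)$. On the two remaining faces the integrand is
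$O(e^{-d}V)=O(e^{-\epsilon n/K+\beta n})$. Thus $\int_{\mathcal D}V\ll n$. Since
$\Psi-G$ is Lipschitz in $(r,d)$ with a bounded constant, it follows that
\[\int_{\I_0}V(0.692n,0.347n,\lambda)\,d\lambda\ll n.\]
At this point $(5r-d)/(4n)>0.778>\h$, so $\Psi\ge(\h-5\epsilon)n$. Therefore
$\int_{\I_0}\Theta^\beta\,d\lambda\ll ne^{5\beta\epsilon n}$, and Markov's
inequality completes the proof.
\end{proof}

\subsection{Approximate double zeros}
Put $\tau=\log_2(2\lambda_-)>0$ and $\gamma=\min\{10^{-4},\tau/20\}$. Let
$\mathcal T_n(\lambda)$ be the sum of $2^{-\|y\|}$ over all
$y\in\Y_n\setminus\{0\}$ such that
\begin{equation}\label{tang}
|y(\lambda)|\le N^{-1+2\gamma},\qquad|y'(\lambda)|\le N^{-1/2+2\gamma}.
\end{equation}

\begin{pro}\label{double}
There is $\kappa\in(0,\gamma/2]$ such that, for large $n$,
\[|\{\lambda\in\I\colon\mathcal T_n(\lambda)>N^{-\kappa}\}|\le N^{-\kappa}.\]
\end{pro}

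\begin{proof}
Write $y=\lambda^jg$ with $g(0)\ne0$. Then \eqref{tang} implies
\begin{equation}\label{smallg}
|g(\lambda)|\le\lambda_-^{-j}N^{-1+2\gamma}\le N^{-\tau/2}.
\end{equation}

First let $\lambda\in\I_0$. By Lemma \ref{compact}, each $y$ satisfies
\eqref{smallg} only on a set of exponentially small measure. If $\alpha>0$ is
small enough, the union of these sets over all $y$ with $\|y\|\le\alpha n$ is
still exponentially small, and we discard it. For the other $y$ we use
$|y|_2^2\le\|y\|+3n/\log n$ and $\log2-2/3>0.02$ to get
\[2^{-\|y\|}\le e^{-0.02\alpha n+o(n)}e^{-2|y|_2^2/3}.\]
Apply Proposition \ref{theta} with $\epsilon=\alpha/600$. At $r=0.692n$ and
$d=0.347n$, condition \eqref{tang} gives $Y_0,Y_1=o(1)$. Also $Y_i=o(1)$ for
$2\le i<k$, because $r-2d=-0.002n$. Hence
\[\mathcal T_n\le e^{-0.02\alpha n+o(n)}\Theta\le e^{-0.01\alpha n+o(n)}\]
outside an exponentially small subset of $\I_0$.

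Now let $\lambda\le0.54$. By Lemma \ref{trans}, \eqref{smallg} forces
$|g'(\lambda)|\ge0.1$. As $g$ has at most $n$ intervals of monotonicity,
\eqref{smallg} holds on a set of measure $O(n\lambda_-^{-j}N^{-1+2\gamma})$. Since
$g'=\lambda^{-j}(y'-jy/\lambda)$, condition \eqref{tang} also forces $j\ge n/3$.
The vectors $y\in\Y_n$ with a given $j$ have total weight at most $2^{n-j+o(n)}$.
Thus
\[\int_{\lambda_-}^{0.54}\mathcal T_n\,d\lambda
\le N^{2\gamma+o(1)}\sum_{j\ge n/3}2^{-\tau j}\le N^{-\tau/5},\]
and Markov's inequality applies.
\end{proof}

Fix a large $n_0$ and let
\[\Lambda=\{\lambda\in\I\colon\mathcal T_n(\lambda)\le2^{-\kappa n}
\text{ for all }n\ge n_0\}.\]
Since $|\I\setminus\Lambda|\to0$ as $n_0\to\infty$, and $\I$ can be enlarged to
exhaust $(1/2,1)$, it suffices to prove our theorems for almost every
$\lambda\in\Lambda$.

Let $\Lambda_n$ be the $2^{-(n+1)/2}$-neighbourhood of $\Lambda$. Choose smooth
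functions $\chi_n$ with $1_{\Lambda_n}\le\chi_n\le1_{\Lambda_{n-1}}$ and
$|\chi_n^{(i)}|\ll_iN^{i/2}$. Each derivative of $y\in\Y_n$ is bounded near $\I$,
uniformly in $y$ and $n$. So Taylor's formula gives, for $n\ge n_0$ and
$\lambda\in\Lambda_{n-1}$,
\begin{equation}\label{stable}
\sum_{y\in\Y_n\setminus\{0\}}2^{-\|y\|}\,
1\big\{|y(\lambda)|\le N^{-1+\gamma},\ |y'(\lambda)|\le N^{-1/2+\gamma}\big\}
\le N^{-\kappa}.
\end{equation}

\subsection{Energy estimates}
Put $T_n=N^{1-\gamma/2}$. Fix a smooth $\varphi$ with
$1_{[-1,1]}\le\varphi\le1_{[-2,2]}$. Fix also a Schwartz function
$\omega\ge1_{[-1,1]}$ whose Fourier transform is supported in $[-1,1]$. The first
lemma says that off-diagonal terms contribute little to the high frequency part of
an energy.

\begin{lem}\label{osc}
Let $\psi$ be a smooth function which vanishes on $[-T_n,T_n]$ and satisfies
$\int|\psi^{(i)}|\ll_iNT_n^{-i}$ for all $i\ge0$. Then for $|\zeta|\le N^{1/2}$,
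\[\sum_{y\in\Y_n\setminus\{0\}}2^{-\|y\|}\Big|\iint\chi_n(\lambda)\psi(\xi)\,
\e(\xi y(\lambda)+\zeta y'(\lambda))\,d\xi\,d\lambda\Big|\ll N^{1-\kappa}.\]
\end{lem}

\begin{proof}
Split the integrand using $\varphi_y(\lambda)=\varphi(2N^{1/2-\gamma}y'(\lambda))$
and $1-\varphi_y$. We have
\[\Big|\int\psi(\xi)\e(\xi t)\,d\xi\Big|\ll_iN(1+T_n|t|)^{-i},\]
which is $O(N^{-4})$ when $|t|>N^{-1+\gamma}$. By \eqref{stable} and the bound
$\#\Y_n\le N^3$, the parts containing $\varphi_y$ contribute $O(N^{1-\kappa})$.

In the other part $|y'|\ge N^{-1/2+\gamma}/2$, and the $i$th derivative of the
amplitude $\chi_n(1-\varphi_y)\e(\zeta y')$ is $O_i(N^{i/2})$. The $i$th
derivative of $1/y'$ is $O_i(N^{1/2-\gamma}N^{i/2})$ there. So each integration by
parts in $\lambda$ gains a factor $N^{1-\gamma}/|\xi|\le N^{-\gamma/2}$. After
sufficiently many steps this part is $O(N^{-4})$ for each $y$.
\end{proof}

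To handle low frequencies, define $\rho\in(0,1)$ by $1+\rho=2^{1-\kappa/2}$. Put
$\theta_j=2\pi(\xi\lambda^j+\zeta j\lambda^{j-1})$ and
\[\M_n(\xi,\zeta)=\prod_{j<n}\frac{1+\rho\cos\theta_j}{1+\rho}
=N^{-1+\kappa/2}\sum_{y\in\{0,\pm1\}^n}(\rho/2)^{\|y\|}
\e(\xi y(\lambda)+\zeta y'(\lambda)).\]
Each factor lies in $[(1-\rho)/2,1]$, so $\M_n$ decreases with $n$.

\begin{lem}\label{low}
For $n\ge n_0$ and $|\zeta|\le N^{1/2}$,
\begin{equation}\label{shell}
\int_{\Lambda_n}\int_{2T_n\le|\xi|\le2T_{n+1}}\M_n(\xi,\zeta)\,d\xi\,d\lambda
\ll N^{-\kappa/2}.
\end{equation}
Moreover, the function
$Z_n(\zeta)=\int_{\Lambda_{n-1}}\int_{|\xi|\le2T_n}\M_n(\xi,\zeta)\,d\xi\,d\lambda$
satisfies
\begin{equation}\label{lowsum}
Z_n(0)\ll1,\qquad2^{-i/2}\int_{|\zeta|\le2^{i/2}}Z_n(\zeta)\,d\zeta
\ll2^{-\kappa i/2}\quad(n_0\le i\le n).
\end{equation}
\end{lem}

\begin{proof}
Majorize the indicator of the range of $\xi$ in \eqref{shell} by a bump function
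supported in $T_n\le|\xi|\le8T_n$. Lemma \ref{osc} then bounds the integral by
$CN^{-1+\kappa/2}(T_n+N^{1-\kappa})$, where $T_n$ comes from $y=0$. This proves
\eqref{shell}.

Summing \eqref{shell} over the levels from $n_0$ to $n-1$ gives $Z_n(0)\ll1$.
Summing it from $i$ to $n-1$ handles the range $|\xi|\ge2T_i$ in the second bound.
On the remaining range use $\M_n\le\M_i$, and insert the majorant
$\omega(\xi/2T_i)\,\omega(2^{-i/2}\zeta)$. After expanding $\M_i$, only the
vectors $y$ with $|y(\lambda)|\le1/(2T_i)$ and $|y'(\lambda)|\le2^{-i/2}$ survive.
By \eqref{stable} their total weight is at most $2$, including $y=0$. So this
range contributes $O(T_i2^{-i+\kappa i/2})=O(2^{-\kappa i/2})$.
\end{proof}

\begin{lem}\label{energy}
Let $v\colon\Y_n\to[0,\infty)$ and $B>0$ satisfy, for all $y,\xi,\zeta,\lambda$,
\[v(y)\le N^{\kappa/4}2^{-\|y\|},\qquad
\Big|\sum_yv(y)\e(\xi y(\lambda)+\zeta y'(\lambda))\Big|\le BN\M_n(\xi,\zeta).\]
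Then for $1\le H\le N^{\gamma/2}$,
\[\int_{\Lambda_n}\sum_{y\ne0}v(y)\,1\{|y(\lambda)|\le H/N\}\,d\lambda
\ll H(B+N^{-\kappa/2}).\]
If we also require $|y'(\lambda)|\le\delta$, where $N^{-1/2}\le\delta\le1$, then
$B$ can be replaced by $B\delta^\kappa$ in the conclusion.
\end{lem}

\begin{proof}
Majorize the indicators by $\chi_n(\lambda)\,\omega(Ny(\lambda)/H)$ and write
\[\omega(Ny(\lambda)/H)=\frac HN\int\widehat\omega(H\xi/N)\,\e(\xi y(\lambda))\,d\xi.\]
Split this integral using $\varphi(\xi/T_n)$. By Lemma \ref{osc}, the high
frequencies contribute $O(HN^{-3\kappa/4})$. In the low frequencies we add the
term $y=0$, at a cost $O(Hv(0)T_n/N)=O(HN^{-\kappa/2})$. The completed sum
contributes $O(HBZ_n(0))=O(HB)$.

For the last claim we may assume $\delta\le2^{-n_0/2}$. Choose $i$ with
$2^{-(i+1)/2}<\delta\le2^{-i/2}$, and insert the further factor
\[\omega(2^{i/2}y')=2^{-i/2}\int\widehat\omega(2^{-i/2}\zeta)\e(\zeta y')\,d\zeta.\]
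Now argue as before, using the second bound in \eqref{lowsum}.
\end{proof}

We next introduce the enlarged family of words. For $J\subset\{0,\dots,n-1\}$ let
\[\Omega^J=\{b\in\Z^n\colon b_j=2\text{ for }j\in J,\ b_j\in\{0,1\}
\text{ for }j\notin J\},\qquad\Omega=\Omega^\varnothing.\]
Let $1_J\in\Omega$ be the indicator of $J$. Define the windows
\[W^J_H(\lambda,x)=\{b\in\Omega^J\colon|b(\lambda)-x|\le H/N\},\qquad
W_H=W_H^\varnothing.\]
Suppose that $J\cup\tilde J$ lies in one class modulo $10$ and has at most
$n/\log n$ elements. Then
\[v_{J,\tilde J}(y)=N^{-1}\#\{(b,\tilde b)\in\Omega^J\times\Omega^{\tilde J}
\colon b-\tilde b=y\}\]
is supported on $\Y_n$ and is at most $2^{-\|y\|}$. Its exponential sum is a
product over $j$. The $j$th factor is $1+\cos\theta_j$ for $j\notin J\cup\tilde J$,
and has modulus at most $1$ otherwise. So Lemma \ref{energy} applies with
$B=C^{\#(J\cup\tilde J)}$. For fixed $H$ and bounded $\#J$ we obtain
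\begin{equation}\label{pairs}
\int_{\Lambda_n}\frac1N\#\{(b,\tilde b)\in(\Omega^J)^2\colon
|b(\lambda)-\tilde b(\lambda)|\le H/N\}\,d\lambda\ll1.
\end{equation}
If in addition $J\ne\varnothing$ and $N^{-1/2}\le\delta\le1$, then
\begin{equation}\label{parallel}
\int_{\Lambda_n}\frac1N\#\{(b,a)\in\Omega^J\times\Omega\colon
|b(\lambda)-a(\lambda)|\le H/N,\ |b'(\lambda)-a'(\lambda)|\le\delta\}\,d\lambda
\ll\delta^\kappa.
\end{equation}

\subsection{The digits of nearby points}
From now on we fix
\begin{equation}\label{const}
A=\lceil4/\kappa\rceil\ge24,\qquad m=10A+1,\qquad p=2^{-m}.
\end{equation}
For $0\le r<10m$ let $M_r=\{0\le j<n\colon j\equiv r\bmod10m\}$. For $z\in\Z^n$
put
\[\bias_r(z)=\frac1{\#M_r}\sum_{j\in M_r}(-1)^{z_j},\qquad
\bias(z)=\max_r|\bias_r(z)|.\]
In this subsection $H$ denotes a fixed positive power of $n$.

\begin{lem}\label{two}
Let $\log^2n\le s\le2n/\log^8n$. For all $(\lambda,x)\in\Lambda_n\times\R$ outside
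a set of measure at most $n^{-s}$, the following holds. If $J,\tilde J$ lie in the
same class $M_r$ and have at most $s$ elements each, and if
$b\in W^J_{2H}(\lambda,x)$ and $\tilde b\in W^{\tilde J}_{2H}(\lambda,x)$ are
distinct, then
\[\bias(b-\tilde b)\le\sqrt{s/n}\,\log n.\]
\end{lem}

\begin{proof}
Put $\beta=\sqrt{s/n}\log n=o(1)$. Fix $J,\tilde J$, any one of the classes, say
$M$, and $t=\pm\beta$. Consider
\[v(y)=v_{J,\tilde J}(y)\exp\Big(t\sum_{j\in M}(-1)^{y_j}\Big)
\le N^{\kappa/4}2^{-\|y\|}.\]
For $j\in M\setminus(J\cup\tilde J)$, the $j$th factor of its exponential sum
satisfies
\[|e^t+e^{-t}\cos\theta_j|\le e^\beta+e^{-\beta}\cos\theta_j
\le2\cosh\beta\cdot\frac{1+\rho\cos\theta_j}{1+\rho},\]
because $e^{-2\beta}\ge\rho$. So Lemma \ref{energy} applies with
$B=C^se^{\beta^2\#M/2}$.

If the bias of $b-\tilde b$ on $M$ exceeds $\beta$ in modulus, then the
exponential factor is at least $e^{\beta^2\#M}$ for one choice of $t$. A pair lies
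in the windows only if $|b(\lambda)-\tilde b(\lambda)|\le4H/N$, and then only for
a set of $x$ of length at most $4H/N$. Summing over $J,\tilde J,M$ and $t$, we
bound the exceptional measure by
\[CH^2(n+1)^{2s}\big(C^se^{-s\log^2n/(30m)}+N^{-\kappa/2}\big)\le n^{-s}.\qedhere\]
\end{proof}

Let $\B_n(k,H)$ be the set of $(\lambda,x)\in\Lambda_n\times\R$ such that some
nonempty set of at most $k$ words in $W_H(\lambda,x)$ has a sum with bias greater
than $n^{-1/5}$. For words $a^1,\dots,a^k$, the frequency of a pattern
$\pi\in\{0,1\}^k$ among the columns $(a^1_j,\dots,a^k_j)$, $j\in M_r$, equals
\begin{equation}\label{pattern}
2^{-k}\sum_{S\subset\{1,\dots,k\}}(-1)^{\sum_{i\in S}\pi_i}
\bias_r\Big(\sum_{i\in S}a^i\Big).
\end{equation}
So outside $\B_n(k,H)$, the columns of any $k$ or fewer distinct words in the
window are uniformly distributed on each $M_r$, up to an error $O(n^{-1/5})$.

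\begin{pro}\label{digits}
For all fixed $k$ and $C$ we have $|\B_n(k,H)|\ll n^{-C}$.
\end{pro}

\begin{proof}
The case $k=1$ follows from Hoeffding's inequality for a uniform word, and $k=2$
then follows from Lemma \ref{two}. Let $k\ge3$. By induction it suffices to
consider $(\lambda,x)\in\B_n(k,H)\setminus\B_n(k-1,H)$. For each such point take
the lexicographically first tuple of distinct words
$a^1,\dots,a^k\in W_H(\lambda,x)$ whose sum has bias greater than $n^{-1/5}$.
Write $\beta_r=\bias_r(\sum a^i)$. By \eqref{pattern}, a pattern $\pi$ has
frequency
\begin{equation}\label{freq}
2^{-k}\big(1+(-1)^{\sum\pi_i}\beta_r\big)+O(n^{-1/5})
\end{equation}
on $M_r$. Put $\delta=\log^{-10}n$.

We use the following double counting twice. Let $E$ be a set of such points, $M$
one of the classes, $s$ an integer as in Lemma \ref{two}, and
$0<\vartheta\le1/2$. Suppose that each $(\lambda,x)\in E$ is assigned a set
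$O(\lambda,x)\subset M$ with at least $2\vartheta\#M$ elements, and that
$s\le\vartheta\#M$. Then a proportion at least $\vartheta^s$ of the $s$-subsets of
$M$ lie in $O(\lambda,x)$.

Call $(\lambda,\tilde x)$ \emph{regular} if it satisfies the conclusion of Lemma
\ref{two} and $\#W_H(\lambda,\tilde x)\le\vartheta^{-2s}$. Since
$\int\#W_H\,dx=2H$, the irregular points have measure
$O(n^{-s}+H\vartheta^{2s})$. Say that an $s$-subset $J$ \emph{arrives} at
$(\lambda,\tilde x)$ if $x=\tilde x-1_J(\lambda)$ satisfies $(\lambda,x)\in E$ and
$J\subset O(\lambda,x)$. Suppose that
\begin{equation}\label{arrive}
\text{at most }(2\vartheta^{-2k})^s\text{ sets arrive at each regular point.}
\end{equation}
The maps $(\lambda,x)\mapsto(\lambda,x+1_J(\lambda))$ preserve measure, and all
points involved lie in a bounded set. Averaging over $J$ and using
$\binom{\#M}s\ge(\#M/s)^s$, we get
\[\vartheta^s|E|\ll n^{-s}+H\vartheta^{2s}+(2\vartheta^{-2k}s/\#M)^s.\]
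In both cases below $\vartheta^{-2k-1}s/n\to0$. Hence $|E|\ll H2^{-s}$, which
suffices because $s\ge\log^2n$. It remains to verify \eqref{arrive}.

\smallskip
\noindent(i) \emph{One of the patterns $(0,\dots,0,1)$ and $(1,\dots,1,0)$ has
frequency at least $\delta$ on some class $M$.}
Exchanging the digits $0$ and $1$ reflects the configuration of points and
preserves the moduli of all biases. So it is enough to treat the first pattern. By
splitting into boundedly many sets, we may fix $M$ and an index $r$ with
$|\beta_r|>n^{-1/5}$. Let $O(\lambda,x)$ be the set of positions in $M$ that carry
the pattern. Take $\vartheta=\delta/2$ and $s=\lceil\log^2n\rceil$.

If $J$ arrives at a regular point $(\lambda,\tilde x)$, then
\[\tilde a^i=a^i+1_J\in W_H(\lambda,\tilde x)\quad(i<k),\qquad
b=a^k+1_J\in W_H^J(\lambda,\tilde x),\]
and $|\bias_r(b+\sum_{i<k}\tilde a^i)|\ge n^{-1/5}/2$. There are at most
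$\vartheta^{-2ks}$ choices for the words $\tilde a^i$. Fix them, and suppose that
there are $P$ possibilities for $b$.

Consider the sign vectors $((-1)^{b_j})_{j\in M_r}$ with the normalized inner
product. By regularity their mutual inner products are $O(n^{-1/2}\log^2n)$. Each
has an inner product of modulus at least $n^{-1/5}/2$ with one fixed unit vector.
Adding them with suitable signs and using the Cauchy--Schwarz inequality gives
\[P^2n^{-2/5}/4\le P+CP^2n^{-1/2}\log^2n.\]
Thus $P\le8n^{2/5}\le2^s$. Since $b$ determines $J$, this proves \eqref{arrive}.

\smallskip
\noindent(ii) \emph{Both patterns have frequency less than $\delta$ on every
class.}
By \eqref{freq}, $k$ is even and $\beta_r=1-O(\delta)$ for all $r$. So
$z=\sum a^i\bmod2$ has $O(\delta n)$ nonzero entries, and the pattern
$(0,\dots,0,1,1)$ has frequency at least $2^{-k}$ on $M=M_0$. Let $O(\lambda,x)$
be the set of positions in $M$ that carry this pattern. Take $\vartheta=2^{-k-1}$
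and $s=\lceil n/\log^8n\rceil$. There are at most $2^s$ possible vectors $z$.

If $J$ arrives at a regular point $(\lambda,\tilde x)$, then
$\tilde a^i=a^i+1_J\in W_H(\lambda,\tilde x)$ for $i\le k-2$. Also
$b=a^{k-1}+1_J$ and $c=a^k+1_J$ are distinct words in $W^J_H(\lambda,\tilde x)$.
As $k$ is even,
\[c-b\equiv z+\sum_{i\le k-2}\tilde a^i\pmod2.\]
The right side takes at most $(2\vartheta^{-2k})^s$ values. So it suffices to show
that $c-b\bmod2$ determines $J$.

Suppose that $\tilde b,\tilde c\in W^{\tilde J}_H(\lambda,\tilde x)$ give the same
residue. Then $u=c-b$ and $\tilde u=\tilde c-\tilde b$ lie in $\{0,\pm1\}^n$ and
have the same support $U$. Let $\mathrm d(\cdot,\cdot)$ denote the number of
positions at which two words have different parity. By regularity,
$\mathrm d=(1/2+o(1))n$ for any two distinct words among those considered here.

The word $w=b+(u+\tilde u)/2$ agrees at each position with $b$ or with $c$, and it
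lies in $W_{2H}^J(\lambda,\tilde x)$. Since
$\mathrm d(b,w)+\mathrm d(w,c)=\mathrm d(b,c)$, we must have $w\in\{b,c\}$. That
is, $\tilde u=\pm u$. After exchanging $\tilde b$ and $\tilde c$ if necessary,
$\tilde u=u$. Then $\tilde b$ agrees with $b$ on $U$, while $b$ agrees with $c$
off $U$. So $\mathrm d(\tilde b,c)=\mathrm d(\tilde b,b)+\mathrm d(b,c)$, which
forces $\tilde b=b$. Hence $\tilde J=J$.
\end{proof}

\subsection{The intensity of the enlarged family}
Let $j_1,\dots,j_m$ be independent, with $j_i$ uniform in $M_{10(i-1)}$, and put
$J=\{j_1,\dots,j_m\}$. These are $m$ distinct multiples of $10$. We write $\E_J$
for expectation over all of them, and $\E_i$ for expectation over $j_i$ alone.

Fix integers $R,K\ge1$ and a bounded uniformly continuous real function $w$. Fix
also a smooth $\phi\ge0$ and a continuous $h$ with $0\le h\le1$, both supported in
$[-R,R]$. We abbreviate $\phi_b=\phi(N(b(\lambda)-x))$ and
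$h_a=h(N(a(\lambda)-x))$, and define
\[\cN(\lambda,x)=\#W_R(\lambda,x),\qquad X^J=\sum_{b\in\Omega^J}\phi_b,\qquad
g_J=1\{\cN\le K\}\prod_{a\in\Omega,\ a|_J=1}(1-h_a).\]

\begin{pro}\label{intensity}
For almost every $\lambda\in\Lambda$,
\[\lim_{n\to\infty}\E_J\int w(x)\Big(X^J-pf_\lambda(x)\int\phi\Big)g_J\,dx=0.\]
\end{pro}

\begin{proof}
We use Hoeffding's decomposition \cite{Hoe},
\[g_J=\sum_{S\subset\{1,\dots,m\}}g_J^S,\qquad
g^S_J=\prod_{i\in S}(1-\E_i)\prod_{i\notin S}\E_i\,g_J,\]
and treat each $S$ separately. We have $|g_J^S|\le2^m$, and $g^S_J=0$ when
$\cN>K$. Moreover, $g_J^S$ is a function of the columns
$(a_{j_i})_{a\in W_R(\lambda,x)}$ with $i\in S$, and it has mean zero in each of
them.

\smallskip
\noindent(i) \emph{The case $\#S\le m-2$.}
We may replace $X^J$ by $\bar X=\prod_{i\notin S}\E_i\,X^J$. The functions
$\bar X$ and $f_\lambda$ are supported in a fixed bounded set. So it suffices to
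show that $\E_J\|\bar X-pf_\lambda\int\phi\|_{L^2(dx)}^2\to0$ for almost every
$\lambda\in\Lambda$. We use Plancherel's theorem and
\begin{equation}\label{ft}
\int X^J\e(\xi x)\,dx=\widehat\phi(\xi/N)\,\frac1N\sum_{b\in\Omega^J}\e(\xi b(\lambda)).
\end{equation}

For fixed $\xi$, \eqref{ft} tends in probability to
$p\int\phi\cdot\int f_\lambda(x)\e(\xi x)\,dx$, because $\min J\to\infty$ in
probability. Its squared modulus is $O(\M_n(\xi,0))$. On $|\xi|\le2T_n$, the
function $\M_n(\xi,0)$ is dominated by the function equal to $1$ for
$|\xi|\le2T_{n_0}$ and to $\M_i(\xi,0)$ for $2T_i<|\xi|\le2T_{i+1}$, $i\ge n_0$.
By \eqref{shell}, this majorant is integrable for almost every
$\lambda\in\Lambda$. Dominated convergence thus disposes of the range
$|\xi|\le2T_n$.

On the remaining range the contribution of $f_\lambda\in L^2$ tends to zero. That
of $\bar X$ is bounded by the nonnegative quantity
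\[\frac1N\sum_yv(y)\int|\widehat\phi(\xi/N)|^2(1-\varphi(\xi/T_n))\,
\e(\xi y(\lambda))\,d\xi,\qquad v=\E\,v_{J,\tilde J}.\]
Here $\tilde J$ is obtained from $J$ by resampling the $j_i$ with $i\notin S$. On
the diagonal, $v(0)\le\mathbb P(J=\tilde J)\ll n^{-2}$. Off the diagonal, Lemma
\ref{osc} applies. So the integral of this quantity against $\chi_n$ is
$O(n^{-2})$. This is summable, and the claim follows.

\smallskip
\noindent(ii) \emph{The case $\#S\ge m-1$.}
Here $\E_Jg_J^S=0$, so the term containing $f_\lambda$ vanishes. It suffices to
prove
\begin{equation}\label{goal}
\int_\Lambda|\mathcal C_n(\lambda)|\,d\lambda\ll n^{-2},\qquad\text{where}\quad
\mathcal C_n(\lambda)=\E_J\int wX^Jg_J^S\,dx.
\end{equation}
Let $\varsigma(\lambda)$ be the sign of $\mathcal C_n(\lambda)$, and put $L=n^A$.
Partition $\R$ into intervals $P$ of length $L/N$, and keep those that meet
$\Lambda$. They lie in $\Lambda_n$.

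Consider one such interval, with left endpoint $\lambda_0$. To $b\in\Omega^J$ we
assign the line $\ell_b(\lambda)=u+v(\lambda-\lambda_0)$, where $u$ is a nearest
point to $b(\lambda_0)$ in $n^{-2}N^{-1}\Z$ and $v$ is a nearest point to
$b'(\lambda_0)$ in $n^{-2}L^{-1}\Z$. On $P$ we have
\begin{equation}\label{line}
|b-\ell_b|\ll n^{-2}N^{-1},\qquad|b'-\ell_b'|\ll L^{-1}.
\end{equation}
All these lines belong to a family $\mathcal L$ of $O(n^4NL)$ lines with bounded
slopes, which does not depend on $J$.

For $\ell\in\mathcal L$, let $\iota_\ell(\lambda,x)$ be the indicator of the two
conditions
\[(\lambda,x)\notin\B_n(8K,L^2),\qquad
|a'(\lambda)-\ell'|>L^{-1/2}\ \text{ for all }a\in W_R(\lambda,x).\]
It does not depend on $J$ either. Define the average along $\ell$ by
\[\mathcal A_J(\ell)=\frac N{|P|}\int_P\int\varsigma(\lambda)w(x)
\phi(N(\ell(\lambda)-x))\,\iota_\ell(\lambda,x)\,g_J^S(\lambda,x)\,dx\,d\lambda=O(1).\]
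We claim that
\begin{equation}\label{reduce}
\int_\Lambda|\mathcal C_n|\,d\lambda\le
\sum_P|P|\,\E_J\frac1N\sum_{b\in\Omega^J}|\mathcal A_J(\ell_b)|+O(n^{-2}).
\end{equation}
Indeed, \eqref{pairs} gives $\int_{\Lambda_n}\int(X^J)^2\,dx\,d\lambda\ll1$. So
imposing the first condition costs $O(|\B_n(8K,L^2)|^{1/2})=O(n^{-2})$, by
Proposition \ref{digits}. Imposing the second costs $O(L^{-\kappa/2})=O(n^{-2})$,
by \eqref{parallel} with $H=2R$ and $\delta=2L^{-1/2}$. Finally, replacing $b$ by
$\ell_b$ inside $\phi$ costs $O(n^{-2})$, by \eqref{line}.

Next we show that, for every fixed $\ell\in\mathcal L$,
\begin{equation}\label{eight}
\E_J\mathcal A_J(\ell)^8\ll L^{-2}.
\end{equation}
Expand the power as an integral over eight points $(\lambda_t,x_t)$ with
$|x_t-\ell(\lambda_t)|\le R/N$, and write $W^{(t)}=W_R(\lambda_t,x_t)$. We may
assume that $\iota_\ell(\lambda_t,x_t)=1$ and $\#W^{(t)}\le K$ for all $t$. If a
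word $a$ lies in two of these windows, then $a-\ell=O(1/N)$ at both parameters. By
the slope condition, those parameters differ by $O(L^{1/2}/N)=O(L^{-1/2}|P|)$. A
graph on eight vertices with no isolated vertex has at most four components. So
the tuples in which every window meets another one contribute $O(L^{-2})$.

For any other tuple some window, say $W^{(1)}$, is disjoint from the union $W^*$
of the others. All eight windows lie in $W_{L^2}(\lambda_1,x_1)$, and
$(\lambda_1,x_1)\notin\B_n(8K,L^2)$. By \eqref{pattern}, the law of the column
$(a_{j_i})_{a\in W^{(1)}\cup W^*}$ is therefore
\[\pi_i\otimes\pi_i^*+\varepsilon_i,\]
where $\pi_i$ and $\pi_i^*$ are its marginals on $W^{(1)}$ and $W^*$, and
$\varepsilon_i$ has total variation $O(n^{-1/5})$. Expand the product of these $m$
laws. A term that uses $\pi_i\otimes\pi_i^*$ for some $i\in S$ contributes
nothing, since $g_J^S(\lambda_1,x_1)$ has mean zero under $\pi_i$. Hence, by
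\eqref{const},
\[\Big|\E_J\prod_{t=1}^8g_J^S(\lambda_t,x_t)\Big|\ll n^{-(m-1)/5}=L^{-2}.\]
This proves \eqref{eight}.

Let $D_J$ be the number of $\ell\in\mathcal L$ with $|\mathcal A_J(\ell)|>n^{-2}$.
By \eqref{eight},
\[\E_JD_J\ll n^4NL\cdot n^{16}L^{-2}\le n^{-4}N.\]
Let $E_J$ be the number of pairs $(b,\tilde b)\in(\Omega^J)^2$ with
$\ell_b=\ell_{\tilde b}$. Such a pair satisfies $|b-\tilde b|\le1/N$ throughout
$P$, so \eqref{pairs} gives $\sum_P|P|\,\E_JE_J\ll N$. By the Cauchy--Schwarz
inequality,
\[\frac1N\sum_{b\in\Omega^J}|\mathcal A_J(\ell_b)|
\le n^{-2}+C(D_J/N)^{1/2}(E_J/N)^{1/2}.\]
Substitute this in \eqref{reduce} and apply the Cauchy--Schwarz inequality in $P$
and $J$. This yields \eqref{goal}.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[\bf Proof of Theorem \ref{local}]
For each $R$, choose countable uniformly dense families of admissible functions
$\phi$ and $h$, including $h=0$. Let $w$ range over the constant $1$ and a
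countable dense subset of $C_c(\R)$. For almost every $\lambda\in\Lambda$,
Proposition \ref{intensity} holds for all these functions and all $K$. By
Proposition \ref{digits}, \eqref{pairs} and the Borel--Cantelli lemma, we may also
assume that, for all $k$ and $R$, the sections
$B_{n,k}=\{x\colon(\lambda,x)\in\B_n(k,n)\}$ satisfy
\[|B_{n,k}|\le n^{-4},\qquad\int\cN^2\,dx\le n^2\]
for large $n$. Fix such a $\lambda$ and omit it from the notation. Then
\begin{equation}\label{negl}
\int_{B_{n,k}}(\cN+f)\,dx\to0\qquad\text{for every }k.
\end{equation}

\smallskip
\noindent(i) \emph{Translation.}
Adding $1_J$ maps the words of $\Omega$ with $a|_J=1$ onto $\Omega^J$, and those
with $a|_J=0$ onto those with $a|_J=1$. Put $t_J=1_J(\lambda)$ and
$Y^J=\sum_{b\in\Omega,\,b|_J=1}\phi_b$. Replacing $x$ by $x+t_J$, we get
\begin{equation}\label{shift}
\int wX^Jg_J\,dx=\int w(x+t_J)\,1\{\cN(x+t_J)\le K\}\,Y^J\prod_{a|_J=0}(1-h_a)\,dx.
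\end{equation}
We have $\int Y^J\,dx=p\int\phi$ and $|\{\cN>K\}|\le2R/K$. So Proposition
\ref{intensity} with $h=0$ and $w=1$ gives
\begin{equation}\label{tail}
\limsup_{n\to\infty}\E_J\int Y^J\,1\{\cN(x+t_J)>K\}\,dx
\le p\int\phi\cdot\sup_{|E|\le2R/K}\int_Ef=:\epsilon_K,
\end{equation}
and $\epsilon_K\to0$ as $K\to\infty$.

\smallskip
\noindent(ii) \emph{Uniform integrability.}
Let $K_1=\max\{4K/p,100/p^3\}$, and suppose that $x\notin B_{n,2}$ and
$\cN(x)\ge K_1$. The number $Z$ of words $a\in W_R(\lambda,x)$ with $a|_J=0$ is at
most $\cN(x+t_J)$. As a function of $J$, the ratio $Z/\cN(x)$ has mean $p+o(1)$
and variance at most $1/K_1+o(1)$. By Chebyshev's inequality,
$\mathbb P(Z\le K)\le p/4$ for large $n$. Thus, for each $b\in W_R(\lambda,x)$,
the event that $b|_J=1$ and $\cN(x+t_J)>K$ has probability at least $p/2$. By
\eqref{negl} and \eqref{tail},
\[\limsup_{n\to\infty}\int_{\{\cN\ge K_1\}}\sum_{b\in\Omega}\phi_b\,dx
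\le2\epsilon_K/p.\]
Since $\sum_b\phi_b\le\|\phi\|_\infty\cN$, the functions $\sum_b\phi_b$ are
uniformly integrable. The indicator of any bounded interval is dominated by one of
our functions $\phi$, so the last assertion of the theorem follows.

\smallskip
\noindent(iii) \emph{Identification of the limit.}
Fix $k$, and suppose that $x\notin B_{n,k}$ and $\cN(x)\le k$. Then the digits
$a_{j_i}$, for $a\in W_R(\lambda,x)$ and $i\le m$, are jointly uniform up to an
error $o(1)$. Hence, uniformly in such $x$,
\begin{align*}
\E_J\Big[Y^J\prod_{a|_J=0}(1-h_a)\Big]
&=p\sum_{b\in\Omega}\phi_b\prod_{a\ne b}(1-ph_a)+o(1),\\
\E_J\prod_{a|_J=1}(1-h_a)&=\prod_a(1-ph_a)+o(1).
\end{align*}
Combine these with \eqref{shift} and Proposition \ref{intensity}. We may replace
$w(x+t_J)$ by $w(x)$, since $t_J\to0$ in probability. Removing the cutoffs at $K$
costs $O(\epsilon_K)$. The excluded values of $x$ are negligible as $k\to\infty$,
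by \eqref{negl} and (ii). We conclude that
\[\int w(x)\Big(\sum_{b\in\Omega}\phi_b\prod_{a\ne b}(1-ph_a)
-f(x)\int\phi\cdot\prod_a(1-ph_a)\Big)dx\to0.\]

The laws of $(x,\eta_{n,x})$ are tight. Let $(x,\eta)$ be a subsequential limit.
We pass to the limit using (ii) and an approximation of $f$ in $L^1$ by continuous
functions. This gives
\[\E\Big[w(x)\sum_{u\in\eta}\phi(u)\prod_{v\in\eta-\delta_u}(1-ph(v))\Big]
=\int\phi\cdot\E\Big[w(x)f(x)\prod_{v\in\eta}(1-ph(v))\Big].\]
The identity extends by approximation to all bounded measurable $w$ and all
nonnegative $\phi,h\in C_c(\R)$ with $h\le1$.

Fix such an $h$, and put $\Phi_x(t)=\E[\prod_{v\in\eta}(1-th(v))\mid x]$. For
$0<t<p$, apply the identity with $(h,th/p)$ in place of $(\phi,h)$. For almost
every $x$ we obtain
\[\Phi_x'(t)=-f(x)\int h\cdot\Phi_x(t),\]
first for rational $t$ and then, by continuity, on all of $(0,p)$. So
$\Phi_x(t)=\exp(-tf(x)\int h)$ there. On the complex disc $|t-1|<1$ we have
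$|1-th|\le1$, so $\Phi_x$ is analytic on that disc. The formula therefore holds at
$t=1$. Letting $h$ run through a countable dense family, we see that the
conditional law of $\eta$ is that of $\Pi_{f(x)}$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Fix $\lambda$ as in Theorem \ref{local}. Let $U$ be independent of $a_*$, with a
density $\phi\in C_c(\R)$, and put
\[x_n=a_*(\lambda)-U/N,\qquad
\Xi_n=\sum_{a\ne a_*}\delta_{N(a(\lambda)-a_*(\lambda))}.\]
Let $\mathsf T_u$ denote translation of a counting measure by $-u$. For bounded
continuous $\Phi$, Theorem \ref{local} and \eqref{mecke} give
\[\E\Phi(x_n,\Xi_n)
=\int\sum_{u\in\eta_{n,x}}\phi(u)\Phi(x,\mathsf T_u(\eta_{n,x}-\delta_u))\,dx
\to\int f(x)\,\E\Phi(x,\Pi_{f(x)})\,dx.\]
The density of $x_n$ is $\sum_{u\in\eta_{n,x}}\phi(u)$, and these densities are
uniformly integrable. By Lusin's theorem, $(f(x_n),\Xi_n)$ therefore converges in
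distribution to $(f(x_*),\Pi_{f(x_*)})$, where $x_*$ has law $\nu_\lambda$. Note
that $f(x_*)>0$ almost surely.

The process in the theorem is the image of $\Xi_n$ under the nondecreasing map
\[t\mapsto N\big(F_\lambda(x_n+(U+t)/N)-F_\lambda(x_n+U/N)\big).\]
We have $F_\lambda'=f$ almost everywhere. By Egorov's theorem and the same uniform
integrability, the map differs from $t\mapsto f(x_n)t$ by a quantity that tends to
zero in probability, uniformly on compact sets. By monotonicity, points outside a
large compact set are mapped outside a given one, with probability close to $1$.
So the limit is $\Pi_{f(x_*)}$ dilated by $f(x_*)$, which has the law of $\Pi_1$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{gaps}]
We may assume that $\lambda$ is transcendental, so that the $\xi_i$ are distinct.
The first $k$ positive points of a counting measure depend continuously on it at
almost every realization of $\Pi_1$. For $\Pi_1$, their successive differences,
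starting from $0$, are independent exponential variables of mean $1$.
\end{proof}

\section{Applications}

In this section $\lambda$ is any parameter for which the conclusion of Theorem
\ref{local} holds.

\subsection{Covering multiplicities}
Balls of radius comparable to $2^{-n}$ around the points $a(\lambda)$ cover
$\Sigma_\lambda$ in the same proportions as balls with independent centres of law
$\nu_\lambda$.

\begin{thm}\label{cover}
Let $E\subset\Sigma_\lambda$ be measurable, $t>0$ and $k\ge0$. The set of
$x\in E$ lying in exactly $k$ of the balls $B(a(\lambda),t2^{-n})$,
$a\in\{0,1\}^n$, has measure tending to
\[\int_E\frac{(2tf_\lambda(x))^k}{k!}e^{-2tf_\lambda(x)}\,dx.\]
\end{thm}

\begin{proof}
The number of these balls containing $x$ is $\eta_{n,x}((-t,t))$, and a Poisson
process almost surely has no point at $\pm t$. Apply Theorem \ref{local} and
approximate $1_E$ in $L^1$ by continuous functions.
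\end{proof}

\subsection{Limsup sets generated by open sets}
For $\alpha>1$ and almost every $\lambda$, Persson and Reeve \cite{PR} proved that
the limsup set of the balls $B(a(\lambda),2^{-\alpha n})$ belongs to
$\mathcal G^{1/\alpha}(\Sigma_\lambda)$. The next statement allows targets of
arbitrary shape, which may depend on the word.

\begin{thm}
Let $0<t<1$. For each $n$ and each $a\in\{0,1\}^n$, let $E_a$ be a nonempty open
subset of $B(a(\lambda),2^{-n})\cap\Sigma_\lambda$. Suppose that
$2^{-n}I_t(E_a)/|E_a|^2$ is bounded uniformly in $n$ and $a$. Then
\[\limsup_{n\to\infty}\bigcup_{a\in\{0,1\}^n}E_a\in\mathcal G^t(\Sigma_\lambda).\]
\end{thm}

\begin{proof}
Fix $n_1$, and let $E$ be the set of points of $\Sigma_\lambda$ that lie in no
ball $B(a(\lambda),2^{-n})$ with $n\ge n_1$ and $a\in\{0,1\}^n$. Theorem
\ref{cover} with $k=0$ gives $|E|=\int_Ee^{-2f_\lambda}$. By a theorem of Mauldin
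and Simon \cite{MS}, an absolutely continuous $\nu_\lambda$ is equivalent to
Lebesgue measure on $\Sigma_\lambda$. Hence $|E|=0$. So the limsup set of the
balls has full measure, and Theorem \ref{hly} applies.
\end{proof}

\end{document}
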